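\documentclass{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\def\Z{\mathbf Z}\def\Q{\mathbf Q}\def\F{\mathbf F}\def\A{\mathbf A}
\def\P{\mathbf P}\def\G{\mathbf G}\def\1{\mathbf 1}
\def\MGL{\mathrm{MGL}}\def\KGL{\mathrm{KGL}}\def\MS{\mathrm{MS}}\def\SH{\mathrm{SH}}
\def\Sm{\mathrm{Sm}}\def\Sch{\mathrm{Sch}}\def\cdh{\mathrm{cdh}}\def\BMS{\mathrm{BMS}}
\def\D{\mathcal D}\def\E{\mathcal E}\def\M{\mathcal M}\def\O{\mathcal O}
\def\tA{\widetilde{\A}^1}\def\ul{\underline}
\DeclareMathOperator{\Spec}{Spec}\DeclareMathOperator{\map}{map}
\DeclareMathOperator{\fib}{fib}\DeclareMathOperator{\cofib}{cofib}
\DeclareMathOperator*{\colim}{colim}

\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}

\title{The Hopkins--Morel equivalence without $\A^1$-invariance}
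\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the canonical map
\[\MGL/(a_1,a_2,\dotsc)\to H\Z\]
is an equivalence of non-$\A^1$-invariant motivic spectra over every quasi-compact quasi-separated derived scheme. Here $\MGL$ is the cobordism spectrum of Annala, Hoyois, and Iwasa, and $H\Z$ represents the motivic cohomology of Elmanto, Morrow, and Bouis. No prime is inverted and resolution of singularities is not used. As an application we determine the slices of $\MGL$ in this setting.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

By Quillen's theorem, killing polynomial generators $a_1,a_2,\dotsc$ of the Lazard ring $L$ in complex cobordism produces ordinary cohomology. Hopkins and Morel found the algebraic analogue over fields of characteristic zero, and Hoyois \cite{Ho1} proved it over all fields after inverting the characteristic exponent. Spitzweck \cite{Sp2} treated mixed characteristic with the residue characteristics inverted, and Bachmann and Hopkins \cite{BH} recently obtained the integral statement. These theorems take place in the Morel--Voevodsky category $\SH(S)$, which loses information when $S$ is singular. For instance, it does not distinguish $k[\epsilon]/\epsilon^2$ from $k$, whereas algebraic $K$-theory does.

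Both sides of the equivalence now have versions that retain this information. Annala, Hoyois, and Iwasa \cite{AI,AHI1,AHI2} constructed a category $\MS(S)\supset\SH(S)$ in which $\A^1$ is not contracted. It contains a universal oriented ring spectrum $\MGL$, from which algebraic $K$-theory itself is recovered by a Conner--Floyd formula. Elmanto and Morrow \cite{EM} in equal characteristic, and Bouis \cite{Bo1,Bo2} in general, constructed the graded pieces of a motivic filtration on algebraic $K$-theory. These are represented by an oriented ring spectrum $H\Z\in\MS(S)$. The first object is built from Grassmannians, and the second is glued from algebraic cycles and topological cyclic homology. Our main result, Theorem~\ref{thm:main}, is that
\begin{equation*}\label{eq:main}\tag{$*$}
\MGL/(a_1,a_2,\dotsc)\longrightarrow H\Z
\end{equation*}
\emph{is an equivalence in $\MS(S)$ for every quasi-compact quasi-separated (qcqs) derived scheme $S$.} The $\A^1$-invariant theorem is the image of this statement in $\SH(S)$. We use that theorem, over fields, as an input.

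The closest earlier work concerns equal characteristic. Burghardt \cite{Bu} showed that motivic spectra are $\A^1$-invariant modulo any prime that is invertible on the base. Park \cite{Pa} proved that $H\Z$ is stable under base change among schemes over a field, using in positive characteristic the recently announced resolution of singularities. The paper \cite{Log} proves, under hypotheses on a field $k$, that smooth proper schemes are $\A^1$-invariant in $\MS(k)$. With \cite{BH}, the last two results give \eqref{eq:main} for schemes over such a field. Our theorem also covers mixed characteristic and derived schemes, and its proof does not depend on any form of resolution.

It follows from \eqref{eq:main} that $H\Z$ is built from dualizable objects and that the slices of $\MGL$ in $\MS(S)$ are motivic cohomology with coefficients in $L$. We do not address the convergence of the resulting spectral sequence.

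\subsection*{Outline of the proof}
Let $C$ be the fiber of \eqref{eq:main}. As in \cite{Ho1}, we show that $C$ has no motivic homology and conclude by a Hurewicz argument.
\begin{enumerate}
\item Closed immersions satisfy a projection formula (\S\ref{sec:proj}). Hence cdh descent survives tensoring with a spectrum defined over the base.
\item $H\Z$ is stable under all base changes (\S\ref{sec:bc}). We follow Park's comparison with syntomic cohomology, with (1) in place of resolution. This reduces the theorem to $S=\Spec\Z$.
\item Over a field $k$, the cdh localization of $\MGL$ is $\A^1$-invariant (\S\ref{sec:cdh}). The proof uses a substitute for logarithmic cohomology, modeled on the $\A^1$-colocalization of \cite{AHI2} but defined with arbitrary singular compactifications. With \cite{BH}, \cite{BEM}, and (1), it gives $H\Z\otimes C=0$ over $k$.
\item Motivic spectra supported on the closed point of a discrete valuation ring have Postnikov towers, and Milnor $K$-theory acts on the layers (\S\ref{sec:sheaves}). Symbols of $1$-units are nilpotent modulo $p^2$, so homology over the residue field detects the bottom layer.
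\item The spectrum $C/p$ is supported at $p$ and bounded below, so it vanishes by (3) and (4) (\S\ref{sec:main}).
\end{enumerate}

\section{Preliminaries}

\subsection{Motivic spectra}
Let $S$ be a qcqs derived scheme. Consider the Nisnevich sheaves of spectra on $\Sm_S$ that satisfy excision for the blowups of $\A^n_X$ along the zero section. The category $\MS(S)$ is obtained from these by inverting $T=(\P^1,\infty)$. An object $M$ has \emph{levels} $M_n$ with $M_n\simeq\Omega_TM_{n+1}$, and $M^{i,n}(X)=\pi_{2n-i}M_n(X)$. We write $M^U$ for the internal Hom from $U_+$ to $M$, and $\tA$ for $\A^1/0$. We use the following facts.
\begin{itemize}
\item[(S1)] $\MS(-)$ satisfies Zariski descent and is continuous along cofiltered limits with affine transition maps. The subcategory $\SH(S)$ of $\A^1$-invariant objects is closed under colimits. The localization $L_{\A^1}$ is compatible with base change, and its kernel is the localizing ideal generated by $\tA$ \cite{AHI1,AHI2}.
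\item[(S2)] Both standard charts of $\P^1$ induce null maps $\A^1_+\to T$. In particular, $0,\infty\colon\1\to\P^1_+$ are homotopic \cite[\S4]{AHI1}.
\item[(S3)] For $f$ smooth and projective, $f_*\simeq f_\sharp\Sigma^{-\Omega_f}$, and $f_*$ satisfies the projection formula \cite[Theorem 5.9]{AHI2}.
\item[(S4)] $\MGL$ is stable under base change and has Chern classes satisfying the Whitney formula. It is a filtered colimit of Thom spectra of virtual bundles of rank $0$ on Grassmannians, and these are dualizable. Over a regular noetherian base, $\MGL\otimes\Q$ is $\A^1$-invariant: it equals $H\Q\otimes\MGL$, and $H\Q$ is $\A^1$-invariant \cite{AHI1,AHI2}.
\item[(S5)] If a prime $p$ is invertible on $S$, then it acts invertibly on $\tA$, so that every $M/p$ is $\A^1$-invariant \cite[Theorem 2.2.3]{Bu}. If $S$ is classical and $M\in\MS(S)$ has trivial \'etale localization, then $\tA\otimes M=0$ \cite[Lemma 2.2]{Pa}. (This lemma rests on \cite{Bu} and does not use resolution.)
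\end{itemize}

Objects of $\MS(S)$ are symmetric spectra, but they can be compared without regard to the symmetries. By a \emph{naive spectrum} we mean a sequence of objects $M_n$ with equivalences $M_n\simeq\Omega_TM_{n+1}$.

\begin{lemma}\label{lem:naive}
Let $\mathcal C$ be a stable presentably symmetric monoidal category and $T\in\mathcal C$. The forgetful functor from $\mathcal C[T^{-1}]$ to naive spectra is fully faithful. In particular, $M\simeq\colim_nT^{-n}\otimes\Sigma^\infty M_n$. It is an equivalence if the cyclic permutation of $T^{\otimes3}$ is the identity.
\end{lemma}

\begin{proof}
The last assertion is due to Robalo \cite{Ro}. The left adjoint of the forgetful functor is a base change of the one for the universal pair $(\mathcal C,T)$, where $\mathcal C$ is the category of symmetric sequences of spectra. There it is the pushforward of local systems of spectra along $\Z\times B\Sigma_\infty\to QS^0$. This map is acyclic, so the pushforward is a localization. Localizations are preserved by base change.
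\end{proof}

\subsection{Motivic cohomology}
Let $\Z(n)$ be the motivic complexes of \cite{Bo1}. They are defined by a multiplicative cartesian square
\[\Z(n)=\Z(n)^{\cdh}\times_{L_\cdh\Z(n)^{\mathrm{TC}}}\Z(n)^{\mathrm{TC}}.\]
On a derived scheme, the two cdh-local terms are evaluated on the classical truncation. We need the following properties.
\begin{itemize}
\item[(M1)] The $\Z(n)$ are finitary Nisnevich sheaves, and they vanish for $n<0$. The $\Z(n)[2n]$ are the levels of an oriented $\mathbb E_\infty$-ring $H\Z_S\in\MS(S)$ \cite{Bo1,Bo2}.
\item[(M2)] On smooth schemes over a field or a Dedekind domain, $\Z(n)$ is Bloch's cycle complex \cite{EM,BoK}. Over such bases, $H\Z$ is therefore the usual $\A^1$-invariant spectrum, and the cohomology sheaves of $\Z(n)$ vanish above degree $n$ \cite{Ge}. Over an infinite field, the $n$th one is the Milnor $K$-theory sheaf $K^M_n$ \cite{Ke}.
\item[(M3)] The map to $\Z(n)$ from its left Kan extension from smooth $\Z$-algebras is a cdh-local equivalence, and $L_\cdh\Z(n)=\Z(n)^\cdh$. On schemes over a field, the $\Z(n)^\cdh$ are $\A^1$-invariant and satisfy the $\P^1$-bundle formula \cite{BEM,Bo1}.
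\item[(M4)] Let $\F_p(n)^\BMS$ be the mod $p$ syntomic cohomology of the $p$-adic completion. The multiplicative map $\F_p(n)\to\F_p(n)^\BMS$ has a cdh sheaf as its cofiber \cite[Theorem B]{Bo1}. Its target is represented by a motivic spectrum that is stable under base change \cite[Examples 6.16 and 9.21]{AHI2}. On smooth $\Z$-schemes both complexes lie in degrees $\geq0$, and the map is an equivalence on strict henselizations at points of characteristic $p$. (It is an isomorphism in degrees $\leq n$ by \cite[Theorem D]{Bo1}, and both sides vanish in higher degrees by (M2) and \cite{AMMN}.)
\item[(M5)] Adams operations split the motivic filtration on rational $K$-theory, naturally and multiplicatively \cite{Bo1}. Thus $\KGL\otimes\Q\simeq\bigoplus_nT^n\otimes H\Z\otimes\Q$, naturally in $S$. The spectrum $\KGL$ is stable under base change \cite{AI}.
\end{itemize}

Fix polynomial generators $a_n\in L_n$ and put
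\[E=\MGL/(a_1,a_2,\dotsc)=\colim_n\ \MGL/a_1\otimes_\MGL\dotsb\otimes_\MGL\MGL/a_n.\]
Over $\Z$, the orientation is an $\mathbb E_\infty$-map $\MGL\to H\Z$, since $H\Z$ is the zeroth slice of $L_{\A^1}\MGL$ in $\SH(\Z)$. Because $H\Z$ vanishes in negative weights, it extends uniquely to an $\MGL$-linear map $E\to H\Z$. Over any $S$, the map \eqref{eq:main} is the base change of this one followed by the canonical map to $H\Z_S$. We denote its fiber by $C_S$.

\begin{theorem}[Hopkins--Morel, Hoyois, Bachmann--Hopkins]\label{thm:BH}
For every field $k$, $L_{\A^1}C_k=0$.
\end{theorem}

This is \cite[Theorem 7.12]{Ho1} together with \cite[Theorem 7.2]{BH}. The choice of generators is immaterial by \cite[\S8.5]{Ho1}.

\subsection{Spectra on large sites}
Let $S$ be a classical affine noetherian scheme of finite dimension. Let $\Sch_S$ be the category of derived schemes almost of finite presentation over $S$ that admit an immersion into some $\P^r_S$. From now on smooth schemes are quasi-projective, which does not change $\MS$. Let $\E_S$ be the category whose objects $(P,Y)$ are closed immersions $Y\to P$ in $\Sch_S$ with $P$ smooth, and whose morphisms are commutative squares. Both categories have finite products and contain $\Sm_S$, the second one via $X\mapsto(X,X)$.

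Let $\mathcal B$ be either category. An object $b$ has a \emph{base}, namely $Y$ if $b=Y$ and $P$ if $b=(P,Y)$. A presheaf $F$ on $\mathcal B$ restricts to a presheaf $r_bF$ on smooth schemes $W$ over that base, by $W\mapsto F(W)$ or $W\mapsto F(W,W\times_PY)$. Let $\D(\mathcal B)$ be the category of $T$-spectra of presheaves on $\mathcal B$ all of whose restrictions are motivic spectra. Left Kan extension induces a symmetric monoidal functor $\MS(S)\to\D(\mathcal B)$, written $M\mapsto\ul M$. For $N\in\D(\Sch_S)$ we write $N_Y=r_YN$.

\begin{lemma}\label{lem:large}
$\D(\mathcal B)$ is a symmetric monoidal localization of the category of $T$-spectra of presheaves. The functors $r_b$ on $\D(\mathcal B)$ are symmetric monoidal and preserve colimits, and $r_b\ul M$ is the base change of $M$.
\end{lemma}

\begin{proof}
We localize at the Nisnevich squares and blowup squares over objects of $\mathcal B$. Such a square pulls back along any morphism to a square of the same kind. Colimits of presheaves are universal, so its product with any presheaf, and its image under any $r_b$, are locally cocartesian. Hence the localization is monoidal and $r_b$ preserves local equivalences. It also preserves local objects, commutes with $\Omega_T$, and preserves colimits and tensor products of presheaves. The last assertion follows from the universal property of $\MS(S)$.
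\end{proof}

We call $N\in\D(\Sch_S)$ a \emph{cdh spectrum} if its levels satisfy excision for abstract blowup squares. This includes invariance under passage to the classical truncation. Thus cdh spectra are the same as $T$-spectra of cdh sheaves on classical schemes. We write $L_\cdh$ for the corresponding localization.

The functors $r_Y$ commute with $L_{\A^1}$, so $L_{\A^1}\ul M$ is a cartesian section of $\SH(-)$. It is therefore a cdh spectrum, by the theorem of Cisinski \cite{Ci} and its derived version \cite{Kh}.

\section{The projection formula}\label{sec:proj}

A six-functor formalism without $\A^1$-invariance is studied in \cite{Six}. We need only one formula of this kind, which we derive directly from (S3).

\begin{lemma}\label{lem:loc}
Let $\pi\colon\E_S\to\Sch_S$ send $(P,Y)$ to $Y$. Then $\pi^*$ is fully faithful on presheaves. Its image consists of the presheaves that invert every morphism inverted by $\pi$. The same holds for the category of immersions $Y\to P$ of classical schemes over a field with $P$ projective.
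\end{lemma}

\begin{proof}
Let $F$ invert these morphisms, and fix $(P,Y)$. The value of $\pi_*F$ at $Y$ is the limit of $F$ over the category $\E_{/Y}$ of pairs $(P',Y')$ with a map $Y'\to Y$. The forgetful functor $u\colon\E_{/(P,Y)}\to\E_{/Y}$ has the right adjoint $v(P',Y')=(P'\times P,Y')$, and $F$ inverts the counit. Since right adjoints are cofinal,
\[\lim F\simeq\lim Fuv\simeq\lim Fu\simeq F(P,Y).\]
The projection from $\lim Fuv$ to $Fuv(P,Y)=F(P\times P,Y)$ is then pullback along the second projection, which is an equivalence. So the counit $\pi^*\pi_*F\to F$ is an equivalence. As $\pi^*$ is conservative, the triangle identity shows that it is fully faithful.
\end{proof}

\begin{proposition}\label{prop:proj}
Let $N\in\D(\Sch_S)$ and $M\in\MS(S)$. Let $g\colon Y\to P$ be a proper morphism in $\Sch_S$ with $P$ smooth over $S$. Then the canonical map
\[g_*N_Y\otimes M_P\to g_*(N_Y\otimes M_Y)\]
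is an equivalence.
\end{proposition}

\begin{proof}
By (S3) it suffices to treat closed immersions $i\colon Y\to P$. Put $\Phi=\pi^*N\otimes\ul M\in\D(\E_S)$. By Lemma~\ref{lem:large}, $r_{(P,Y)}\Phi=i_*N_Y\otimes M_P$. This spectrum vanishes on $P-Y$.

We claim that $\Phi$ inverts each morphism $h\colon(P',Y)\to(P,Y)$ that is the identity on $Y$. If $h$ is a Nisnevich neighborhood of $Y$, this is excision. If $h$ is smooth and projective, it is (S3). Suppose next that $h$ is smooth. The claim is Zariski-local on $P$, and we may shrink $P'$ around $Y$. So we may assume that $h$ factors through an \'etale map $P'\to\P^r_P$. The preimage of $Y\subset\P^r_P$ contains $Y$ as an open and closed subscheme. After removing the rest of it, $P'$ is a Nisnevich neighborhood of $Y$, and the claim follows. In general, $h$ is a section of $(P'\times P,Y)\to(P',Y)$ followed by the other projection, and both projections are smooth.

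By Lemma~\ref{lem:loc}, $\Phi=\pi^*\Psi$ for a $T$-spectrum $\Psi$ of presheaves on $\Sch_S$. The blowup squares defining $\D(\Sch_S)$ lift to $\E_S$, and so do Zariski coverings. Excision for a Nisnevich neighborhood $Y'\to Y$ of a closed subscheme $Z$ is then a Zariski-local question along $Z$. Locally $Y'$ is the pullback of an \'etale $P$-scheme, and the latter is a Nisnevich neighborhood of $Z$ in $P$. Hence $\Psi\in\D(\Sch_S)$.

The functor $\pi^*\colon\D(\Sch_S)\to\D(\E_S)$ is fully faithful. Its left adjoint $\pi_!$ is symmetric monoidal, because $\pi$ preserves products. Therefore
\[\Phi\simeq\pi^*\pi_!(\pi^*N\otimes\ul M)\simeq\pi^*(N\otimes\ul M).\]
Applying $r_{(P,Y)}$ gives the formula.
\end{proof}

\begin{corollary}\label{cor:cdh}
If $N$ is a cdh spectrum and $M\in\MS(S)$, then $N\otimes\ul M$ is a cdh spectrum.
\end{corollary}

\begin{proof}
Given an abstract blowup square over $Y$, embed $Y$ as a closed subscheme of a smooth scheme $P$. The pushforwards of $N$ from the four corners form a cartesian square in $\MS(P)$. Tensor it with $M_P$ and apply Proposition~\ref{prop:proj}.
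\end{proof}

\section{Base change for motivic cohomology}\label{sec:bc}

\begin{theorem}\label{thm:bc}
For every qcqs derived scheme $f\colon S\to\Spec\Z$, the map $f^*H\Z_\Z\to H\Z_S$ is an equivalence.
\end{theorem}

\begin{proof}
By Zariski descent, continuity, and finitarity, we may assume that $S\in\Sch_\Z$. Let $\mathbf H\in\D(\Sch_\Z)$ have levels $\Z(n)[2n]$, and put $H=H\Z_\Z$. We must show that $\ul H\to\mathbf H$ is an equivalence. This holds rationally by (M5).

Fix a prime $p$. By (M4) there is a cofiber sequence of $\mathbf H$-modules
\[\mathbf H/p\to\mathbf B\to\mathbf F\]
in which $\mathbf F$ is a cdh spectrum. Let $B,F\in\MS(\Z)$ be the restrictions of $\mathbf B$ and $\mathbf F$. We have $\ul B\simeq\mathbf B$ by (M4), and $\ul H\to\mathbf H$ is an $L_\cdh$-equivalence by (M3). So $\ul F\to\mathbf F$ is an $L_\cdh$-equivalence. It remains to prove that $\ul F$ is a cdh spectrum.

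We first show that $\tA\otimes F=0$. Let $j$ be the inclusion of $\Spec\Z[1/p]$. Since a power of $p$ kills $F$, (S5) gives $\tA\otimes j_\sharp j^*F=0$. By Lemma~\ref{lem:naive}, the cofiber of $j_\sharp j^*F\to F$ is a colimit of twists of the suspension spectra of the sheaves $F_n/j_\sharp j^*F_n$. By (M4) these sheaves are truncated and have trivial \'etale stalks, so their \'etale sheafifications vanish. The second part of (S5) now applies to this cofiber.

The fiber of $\ul H\to L_{\A^1}\ul H$ lies in the localizing ideal generated by $\tA$. Consequently
\[\ul H\otimes\ul F\simeq(L_{\A^1}\ul H)\otimes\ul F.\]
The right-hand side is a cdh spectrum by Corollary~\ref{cor:cdh}. As $F$ is an $H$-module, $\ul F$ is a retract of the left-hand side.
\end{proof}

In particular, $C_S$ is the base change of $C_\Z$.

\section{The cdh localization of \texorpdfstring{$\MGL$}{MGL}}\label{sec:cdh}

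In this section $k$ is a field, and schemes are classical and quasi-projective over $k$. Put $R=L_\cdh\ul\MGL$. For a scheme $X$, let $\M(X)$ be the category of $R$-modules in $T$-spectra of cdh sheaves on schemes over $X$. We denote its unit by $\1$, so that $\map(\1,T^n)=R_n(X)$.

For every $f\colon Y\to X$, the restriction $f^*$ has a left adjoint $f_\sharp$ and a right adjoint $f_*$. As for any slice of a topos, both commute with arbitrary base change and $f_\sharp$ satisfies the projection formula. We also write $Y$ for $f_\sharp\1$.

\subsection{The projective line}

\begin{lemma}\label{lem:c1}
Let $\sigma$ be a section of a line bundle $\mathcal L$ on $Y$, with zero locus $D$. Then $c_1(\mathcal L)\colon\1\to T$ lifts to $T\otimes D$ in $\M(Y)$.
\end{lemma}

\begin{proof}
It suffices to show that $c_1(\mathcal L)$ becomes null after tensoring with the cofiber $Y/D$. Let $\Gamma\subset\P^1\times\P(\O\oplus\mathcal L)$ be defined by $\sigma x_1y_0=x_0y_1$. Its two projections are proper and are isomorphisms over $Y-D$. By cdh descent, they become equivalences after tensoring with $Y/D$.

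The scheme $\Gamma$ contains the sections $(0,0)$ and $(\infty,\infty)$. By (S2), the two standard sections of $\P(\O\oplus\mathcal L)$ therefore become homotopic after tensoring with $Y/D$. The tautological line bundle restricts to $\O$ along one of them and to $\mathcal L$ along the other.
\end{proof}

\begin{lemma}\label{lem:P1}
Let $q\colon\P^1_X\to X$ be the projection and $s$ the section at infinity. For $N\in\M(X)$, put $K=\fib(q^*N\to s_*N)$. Then $q_\sharp K\to N$ is an equivalence.
\end{lemma}

\begin{proof}
Let $\eta\colon T\to\P^1_+$ be the fiber of $\P^1_+\to\1$. Consider
\[\beta\colon T\otimes q_*K\xrightarrow{\ \eta\ }q_\sharp q^*q_*K\to q_\sharp K.\]
Since $q_*K=\Omega_TN$, the composite of $\beta$ with $q_\sharp K\to N$ is the evaluation map, which is an equivalence. So it suffices to show that $\beta$ is a split epimorphism.

Let $q_1,q_2$ be the projections of $\P^1_X\times_X\P^1_X$, and $\Delta$ the diagonal. By Lemma~\ref{lem:c1}, $c_1(\O(\Delta))$ lifts to $\gamma\colon\1\to T\otimes\Delta$. It gives a map
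\[\epsilon\colon q^*q_\sharp K=q_{2\sharp}q_1^*K\to q_{2\sharp}(T\otimes\Delta\otimes q_1^*K)=T\otimes K,\]
with adjoint $\alpha\colon q_\sharp K\to T\otimes q_*K$. Up to automorphisms, $T\otimes\beta\alpha$ is $q_\sharp(\epsilon)\circ\eta$. Because $qq_2=qq_1$, this map equals $q_\sharp(u\otimes K)$, where $u$ is the composite
\[T\xrightarrow{\ \eta\ }q_{1\sharp}\1\xrightarrow{\ q_{1\sharp}\gamma\ }T\]
in $\M(\P^1_X)$. The second arrow is adjoint to $c_1(\O(\Delta))$. Hence $u\in R^{0,0}(\P^1_X)$ restricts at infinity to $c_1(\O(1))\circ\eta=\pm1$. By (S2), a class vanishing at infinity vanishes on both charts, so it has square zero. Thus $u$ is a unit, and $\beta\alpha$ is an equivalence.
\end{proof}

\subsection{Cohomology with a boundary condition}

\begin{proposition}\label{prop:R}
The spectrum $R$ is $\A^1$-invariant.
\end{proposition}

\begin{proof}
We construct an $\A^1$-invariant cdh spectrum $R^\dagger$ and a map $R^\dagger\to R$ that is an equivalence on projective schemes. This suffices. Indeed, by (S4), $R$ lies in the localizing subcategory generated by twists of projective schemes. So the identity of $R$ lifts to $R^\dagger$, and $R$ is a retract of $R^\dagger$.

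Consider pairs $(X,U)$ with $X$ projective and $U\subset X$ open. A morphism $(X',U')\to(X,U)$ is a morphism $X'\to X$ carrying $U'$ into $U$. Let $i\colon D\to X$ be a closed complement of $U$, and define
\[I_U=\fib(\1\to i_*\1)\in\M(X),\qquad R^\dagger_n(X,U)=\map(I_U,T^n).\]
The formation of $I_U$ commutes with base change, and $i^*I_U=0$. Descent for closed coverings gives
\begin{equation}\label{eq:MV}
I_{U_1\cup U_2}\simeq I_{U_1}\sqcup_{I_{U_1\cap U_2}}I_{U_2}.
\end{equation}

Since $i^*i_*\simeq\mathrm{id}$, the spectrum $R_n^\dagger(X,U)$ is the mapping spectrum from $\1$ to $T^n$ in the Verdier quotient $\M(X)/i_*\M(D)$. By base change, these quotients form a presheaf of categories on pairs, which maps to $(X,U)\mapsto\M(U)$. So $R^\dagger_n$ is a presheaf on pairs with a map to $(X,U)\mapsto R_n(U)$. This map is an equivalence when $U=X$.

Composition with the tautological map $T^n\to T^{n+1}$ over $\P^1$ defines compatible bonding maps. They are equivalences because $R^\dagger_n(X\times\P^1,U\times\P^1)=\map(I_U,(T^n)^{\P^1})$.

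\emph{Independence of $X$.} The presheaf $G_U(Y)=\map(I_U|_Y,T^n)$ on schemes over $X$ is a cdh sheaf that vanishes on schemes over $D$. Hence $G_U(X)\simeq G_U(X')$ whenever $X'\to X$ is projective and is an isomorphism over $U$. Suppose that $(X',U')\to(X,U)$ induces an isomorphism $U'\cong U$. The preceding remark applies to the maps from the schematic closure of $U'$ to both $X'$ and $X$, so $R_n^\dagger$ inverts this morphism. Now apply Lemma~\ref{lem:loc} to the presheaf $(U\to P)\mapsto R^\dagger_n(\overline U,U)$. We find that $R_n^\dagger$ descends to a presheaf on schemes, as do the bonding maps and the map to $R_n$.

\emph{Abstract blowups.} Let $U'\to U$ be projective and an isomorphism outside $Z$. Extend it to $g\colon X'\to X$ with $g^{-1}(U)=U'$. Apply $G_U$ to the abstract blowup square of $g$ with center $\overline Z\cup D$. We have $G_U(\overline Z\cup D)\simeq G_U(\overline Z)$, and likewise for the preimages. This is the required excision.

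\emph{Nisnevich squares.} Let $U'\to U$ be \'etale and an isomorphism over a closed subscheme $Z$, with preimage $Z'$. Extend it to $g\colon(X',U')\to(X,U)$. Define cdh sheaves over $X$ and $X'$ by
\[G=\fib(G_U\to G_{U-Z}),\qquad G'=\fib(G_{U'}\to G_{U'-Z'}).\]
We must show that $G(X)\to G'(X')$ is an equivalence.

The subscheme $Z'$ is open and closed in $g^{-1}(Z)$; let $Z''$ be its complement there. Let $\Omega\subset X$ and $\Omega',\Omega''\subset X'$ be the sieves of morphisms whose image misses $Z$, $Z'$, and $Z''$, respectively. Then $G$ vanishes on $\Omega$ and $G'$ vanishes on $\Omega'$. By \eqref{eq:MV}, $G\to G'$ is an equivalence on $\Omega''$. It therefore suffices to show that the maps
\[\Omega'\sqcup_{\Omega'\cap\Omega''}\Omega''\to X',\qquad\Omega\sqcup_{\Omega'\cap\Omega''}\Omega''\to X\]
are cdh-local isomorphisms, for then $G(X)\simeq G(\Omega'')\simeq G'(\Omega'')\simeq G'(X')$. These are pushouts of presheaves of sets along monomorphisms. By \cite{GK}, we may test them on henselian valuation rings $W$.

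The points of $\Spec W$ are totally ordered by specialization, so a map $\Spec W\to X'$ cannot meet both $Z'$ and $Z''$. This settles the first map. For the second, we must show that every $w\colon\Spec W\to X$ meeting $Z$ has a unique lift meeting $Z'$. The closed set $w^{-1}(\overline Z)$ is irreducible, and its generic point $\mathfrak p$ lies over $Z$. Any lift meeting $Z'$ misses $Z''$, so it sends $\mathfrak p$ into $Z'$. The ring $W_{\mathfrak p}$ is henselian, so $\Spec W_{\mathfrak p}\to U$ has a unique lift to $U'$. That lift extends uniquely to $\Spec W\to X'$ by the valuative criterion.

\emph{Homotopy invariance.} By descent for closed coverings, in $\M(\P^1_X)$ we have $I_{U\times\A^1}=\fib(q^*I_U\to s_*I_U)$. Lemma~\ref{lem:P1} gives $q_\sharp I_{U\times\A^1}\simeq I_U$. Hence $R_n^\dagger(U)\simeq R_n^\dagger(U\times\A^1)$.

Thus $R^\dagger$ is a naive spectrum of $\A^1$-invariant cdh sheaves. The cyclic permutation of $T^{\otimes3}$ is the identity among such sheaves. By Lemma~\ref{lem:naive}, $R^\dagger\to R$ is a map of cdh spectra.
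\end{proof}

\begin{corollary}\label{cor:homology}
For every field $k$, $H\Z_k\otimes C_k=0$ in $\MS(k)$.
\end{corollary}

\begin{proof}
We omit the subscript $k$. The spectrum $L_\cdh\ul E$ is built from twists of $R$, so it is $\A^1$-invariant. By Theorem~\ref{thm:bc} and (M3), $L_\cdh\ul{H\Z}$ has levels $\Z(n)^\cdh[2n]$ and is $\A^1$-invariant too. Hence so is $L_\cdh\ul C$. But $\ul C$ is $\A^1$-acyclic by Theorem~\ref{thm:BH}. It follows that $L_\cdh\ul C=0$.

By Corollary~\ref{cor:cdh}, $(L_{\A^1}\ul{H\Z})\otimes\ul C$ is a cdh spectrum, so the unit map from $\ul C$ to it is null. Restricting to smooth schemes, we see that the unit map $C\to H\Z\otimes C$ is null. Since $H\Z$ is a ring, $H\Z\otimes C=0$.
\end{proof}

\section{Homotopy sheaves along the special fiber}\label{sec:sheaves}

Fix a prime $p$. Let $V=\Z[t]_{(p)}$, a discrete valuation ring with infinite residue field $k=\F_p(t)$. Let $i\colon\Spec k\to\Spec V$ be the closed point. We write $X_s$ for the special fiber of $X$, and $\MS_s(V)$ for the category of motivic spectra that vanish over $V[1/p]$. Homotopy sheaves and truncations refer to the Nisnevich topology.

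\subsection{Postnikov towers}

\begin{proposition}\label{prop:t}
Let $M\in\MS_s(V)$ and $r\in\Z$.
\begin{enumerate}
\item A section of $\pi_jM_n$ over $X$ vanishes if it vanishes at the generic points of $X_s$.
\item If $U$ is a product of copies of $\A^1$ and $\G_m$, then $(\pi_jM_n)^U\simeq\pi_j(M_n^U)$, where the left-hand side is derived.
\item The sheaves $\tau_{\geq r+n}M_n$ are the levels of an object $\tau_{\geq r}M\in\MS_s(V)$.
\end{enumerate}
\end{proposition}

\begin{proof}
Put $F=M_n$, and write $F_Z$ for sections with support in $Z$.

(1) We follow \cite{CTHK}. Let $Z\subset X_s$ be closed and nowhere dense. Apply Gabber's presentation theorem \cite[Theorem 3.1.1]{CTHK} to $X_s$, and lift the coordinate functions. Near any point of $X_s$ we obtain an \'etale map $X\to\A^1_B$, with $B$ smooth over $V$, which is a Nisnevich neighborhood of $Z$ and makes $Z$ finite over $B$. Let $Z_0\subset B$ be the image of $Z$. Since $Z$ is closed in $\P^1_B$ and misses infinity, the map $F_Z(X)=F_Z(\A^1_B)\to F_{\A^1_{Z_0}}(\A^1_B)$ factors through
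\[(\Omega_TF)_{Z_0}(B)\to(F^{\A^1})_{Z_0}(B),\]
which is null by (S2). This is the effacement property of \emph{loc.\ cit}. Hence the Cousin complex, with terms
\[\bigoplus_{x\in X_s^{(c)}}\pi_{j-c}F_x(X)\qquad(c\geq0),\]
is a resolution of $\pi_jF$. Its terms are pushed forward from points, so they are acyclic for the Nisnevich topology. This proves (1).

(2) By induction we may take $U=\A^1$ or $\G_m$. We show that the Cousin complex of $F^U$ on $X$ maps quasi-isomorphically to that of $F$ on $X\times U$. Filter both by codimension in $X_s$. Let $x\in X_s$, let $\xi$ be the generic point of $U_x$, and let $y$ range over its closed points. There is a cofiber sequence
\[\textstyle\bigoplus_yF_y\to(F^U)_x\to F_\xi.\]
Each $y$ is closed in $\P^1_x$ and differs from $\infty$, so the first map is null by (S2). The long exact sequence thus breaks into short exact sequences. These say that the map is a quasi-isomorphism on graded pieces.

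(3) Cover $\P^1$ by its two charts. By (S2), the Mayer--Vietoris sequence computing $\Omega_TF$ breaks into short exact sequences of homotopy sheaves. Together with (2), this gives
\[\Omega_T(\pi_jF)\simeq(\pi_{j-1}\Omega_TF)[-1].\]
Smooth $V$-schemes have finite cohomological dimension, so $\Omega_T\tau_{\geq j}F\simeq\tau_{\geq j-1}\Omega_TF$. The truncations therefore form a $T$-spectrum. It remains to prove that each $G=\pi_jF$ satisfies excision for the blowup of $\A^m$ at the origin, over any smooth base. We use induction on $m\geq2$.

Let $B$ be the blowup of $\A^2$ and $D$ its exceptional divisor. The scheme $B$ is the union of two copies of $\A^2$ along $\A^1\times\G_m$, and $D$ is a retract of $B$. By (2), $G^{B/D}$ has cohomology sheaves only in degrees $0$ and $1$. So we have exact sequences
\[0\to\mathcal H^1\big((\pi_{j+1}F)^{B/D}\big)\to\pi_j(F^{B/D})\to\mathcal H^0\big((\pi_jF)^{B/D}\big)\to0.\]
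The middle term is $\pi_j(F^{\A^2/0})=G^{\A^2/0}$, and the second map is injective by (1). Hence all the $\mathcal H^1$ vanish and $G^{\A^2/0}\simeq G^{B/D}$.

Now let $m\geq3$. Let $\ell\subset\A^m$ be a coordinate axis, and let $X_1$ and $X_2$ be the blowups of $\A^m$ along $0$ and along $\ell$. Let $\ell'\subset X_1$ be the strict transform of $\ell$. The blowup $X_{12}$ of $X_1$ along $\ell'$ is also the blowup of $X_2$ along its fiber over $0$, which has codimension $2$. Indeed, the two fans coincide. Let $D\subset X_2$ and $D'\subset X_{12}$ be the exceptional divisors over $\ell$ and $\ell'$, so that $D'\cong D$ and $\ell'\cong\ell$.

For a scheme $Y$ over $\A^m$, write $G[Y]$ for the cohomology of $Y$ relative to its fiber over $0$. All blowups below are Zariski-locally products of a smooth scheme with a blowup of $\A^{m'}$ at the origin, with $m'<m$. The inductive hypothesis, applied to the total spaces and to the fibers over $0$, gives
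\[G[\A^m]\simeq G[X_2]\times_{G[D]}G[\ell],\qquad G[X_1]\simeq G[X_{12}]\times_{G[D']}G[\ell'],\qquad G[X_2]\simeq G[X_{12}].\]
Hence $G[\A^m]\simeq G[X_1]$, as required.
\end{proof}

We write $\pi_rM\in\MS_s(V)$ for the object with levels $(\pi_{r+n}M_n)[n]$, and we view it as a graded sheaf. By Proposition~\ref{prop:t}, objects of this form are closed under kernels and cokernels. We call $M$ \emph{bounded below} if $\pi_rM=0$ for $r\ll0$.

\subsection{A Hurewicz theorem}
For a unit $u$ on $X$, let $\{u\}\in\MGL^{1,1}(X)$ be its image under the map induced on $\pi_1$ by $c_1\colon\mathrm{Pic}(X)\to\Omega^\infty\MGL_1(X)$. This is additive in $u$. The next lemma is the oriented case of the relations proved in \cite{Ho2}.

\begin{lemma}\label{lem:KM}
If $M\in\MS_s(V)$ is an $\MGL$-module, the classes $\{u\}$ make $\pi_rM$ a graded $K^M_*$-module. Up to sign, its bonding maps are multiplication by the class of $\O(1)$ in $H^1(\P^1,K_1^M)$.
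\end{lemma}

\begin{proof}
Let $a$ and $b=1-a$ be units in a local ring $A$, and let $\mathcal L_a,\mathcal L_b\colon S^1\times S^1\to\mathrm{Pic}(A)$ be the corresponding loops on the two factors. The map $(\mathcal L_a-1)(\mathcal L_b-1)$ to $K$-theory factors through $S^2$, where it is the Steinberg symbol. It is therefore null. So $\mathcal L_a\oplus\mathcal L_b$ and $\mathcal L_a\mathcal L_b\oplus\O$ agree in $B\mathrm{GL}(A)^+$. Any map from $B\mathrm{GL}(A)$ to an infinite loop space factors through the plus construction. Comparing $c_2$ thus gives $\{a\}\{b\}=0$.

The bonding maps of $M$ are multiplication by $\pm c_1(\O(1))$, and this class is the Mayer--Vietoris boundary of the symbol of the coordinate on $\G_m$. The second assertion follows.
\end{proof}

\begin{lemma}\label{lem:nil}
Let $A$ be a henselian discrete valuation ring with uniformizer $p$ and infinite residue field. For $u_1,\dotsc,u_4\in1+pA$, the symbol $\{u_1,\dotsc,u_4\}$ is divisible by $p^2$ in $K_4^M(A)$.
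\end{lemma}

\begin{proof}
Every element of $1+p^4A$ is a $p^2$th power. So $K_4^M(A)/p^2$ depends only on $A/p^4$, and we may assume that $A$ is complete. This group then injects into $K^M_4(A[1/p])/p^2$ by \cite[Theorem 4.1]{LM}. The unit filtration on the Milnor $K$-theory of $A[1/p]$ is multiplicative \cite[Lemma 4.1]{BK}. So our symbol is a sum of symbols with an entry in $1+p^4A$.
\end{proof}

\begin{proposition}\label{prop:hur}
Let $M\in\MS_s(V)$ be a bounded below $\MGL$-module killed by $p^2$. If $H\Z_k\otimes i^*M=0$, then $M=0$.
\end{proposition}

\begin{proof}
Suppose that $M\neq0$, and let $G=\pi_rM$ be its lowest nonzero homotopy object. The truncation map $M\to G[r]$ is nonzero.

Put $U=\Spec V[x,(1+px)^{-1}]$. It has the same special fiber as $\A^1$, so Proposition~\ref{prop:t}(2) applies to its powers. Multiplication by $\{1+px_1\}\dotsb\{1+px_m\}$ defines a map $M\to(T^m[-m]\otimes M)^{U^m}$. Let $G^{(m)}\subset G$ be the kernel of the induced map on $\pi_r$. These are objects of $\MS_s(V)$ and graded $K_*^M$-submodules of $G$. By Proposition~\ref{prop:t}(1) and Lemma~\ref{lem:nil},
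\[0=G^{(0)}\subset G^{(1)}\subset\dotsb\subset G^{(4)}=G.\]

Specializing the last variable shows that $G'=G^{(m)}/G^{(m-1)}$ is killed by the symbols of $1+p\O$. For a local ring $A$ with residue characteristic $p$, the quotient of $K_*^M(A)$ by these symbols is $K_*^M(A/p)$. So $G'$ is a graded module over $i_*K^M_*$.

The functor $i_*$ is exact on Nisnevich sheaves. By (M2), truncation therefore gives a map of graded rings from $(i_*\Z(n)[2n])_n$ to $(i_*K_n^M[n])_n$. This makes $(G'_n[n])_n$ the levels of a module over $i_*H\Z_k$. By Lemmas~\ref{lem:KM} and~\ref{lem:naive}, its underlying motivic spectrum is $G'$.

On the other hand, Proposition~\ref{prop:proj} gives
\[i_*H\Z_k\otimes M\simeq i_*(H\Z_k\otimes i^*M)=0.\]
Hence $\map(M,G')=0$ for each of the four quotients. Then $\map(M,G)=0$, a contradiction.
\end{proof}

\section{The Hopkins--Morel equivalence}\label{sec:main}

We write $C=C_\Z$ and keep the notation $V$ of the previous section.

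\begin{lemma}\label{lem:away}
The spectrum $C\otimes\Q$ is zero, and $C/p$ vanishes over $\Z[1/p]$.
\end{lemma}

\begin{proof}
Both are $\A^1$-invariant, the first by (S4) and (M2), the second by (S5). By localization and continuity, an object of $\SH$ over $\Z$ or $\Z[1/p]$ vanishes if its pullbacks to all residue fields do. These pullbacks vanish by Theorems~\ref{thm:bc} and~\ref{thm:BH}.
\end{proof}

\begin{lemma}\label{lem:bounded}
The spectrum $M=C_V/p\in\MS_s(V)$ is bounded below.
\end{lemma}

\begin{proof}
Let $Q$ be the cofiber of $\tau_{\geq-1}M\to M$, so that $Q_n$ is $(n-2)$-truncated. By (M2), the $n$th level of $H\Z/p[-1]$ is $(n-1)$-connective. By Lemma~\ref{lem:naive}, every map $H\Z/p[-1]\to Q$ is null. Hence $M\to Q$ extends to $E/p$.

A Thom spectrum of rank $0$ is Zariski-locally a suspension spectrum. By (S4), $E/p$ is thus built by colimits and extensions from the objects $T^m\otimes X_+$ with $m\geq0$. These admit no nonzero maps to $Q$ or its desuspensions, since $Q_0$ is $(-2)$-truncated. So $M\to Q$ is null. This map is surjective on homotopy sheaves, whence $Q=0$.
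\end{proof}

\begin{lemma}\label{lem:cons}
Let $M\in\MS(\Z_{(p)})$ be an $\MGL$-module killed by a power of $p$. If $M_V=0$, then $M=0$.
\end{lemma}

\begin{proof}
Let $x\in M^{*,*}(X)$. By continuity, $x$ vanishes on $X\times U$ for some open $U\subset\P^1_{\Z_{(p)}}$ that meets the special fiber. Lift an irreducible polynomial over $\F_p$ of large degree $d$ prime to $p$. This gives a section of $\O(d)$ whose zero locus $Z$ lies in $U$.

The class $c_1(\O(d))=d\,c_1(\O(1))$ vanishes on $\P^1-Z$, and the opens $U$ and $\P^1-Z$ cover $\P^1$. Hence $dx\cdot c_1(\O(1))=0$ on $\P^1_X$. So $dx=0$, and $x=0$.
\end{proof}

\begin{theorem}\label{thm:main}
For every qcqs derived scheme $S$, the map
\[\MGL/(a_1,a_2,\dotsc)\to H\Z\]
is an equivalence in $\MS(S)$.
\end{theorem}

\begin{proof}
By Theorem~\ref{thm:bc} it suffices to prove that $C=0$. Fix a prime $p$. The $\MGL$-module $C_V/p$ is killed by $p^2$. It lies in $\MS_s(V)$ by Lemma~\ref{lem:away}, and it is bounded below by Lemma~\ref{lem:bounded}. Its pullback to $k$ is $C_k/p$, which is $H\Z_k$-acyclic by Corollary~\ref{cor:homology}. So $C_V/p=0$ by Proposition~\ref{prop:hur}.

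By Lemma~\ref{lem:cons}, $C/p$ vanishes over $\Z_{(p)}$. It also vanishes over $\Z[1/p]$, so it is zero. As this holds for every $p$, we get $C\simeq C\otimes\Q$. This is zero by Lemma~\ref{lem:away}.
\end{proof}

\section{Applications}

Let $S$ be a qcqs derived scheme.

\subsection{Smash products with motivic cohomology}

\begin{corollary}
The spectrum $H\Z_S$ lies in the localizing subcategory of $\MS(S)$ generated by dualizable objects. The tensor product $H\Z_S\otimes H\Z_S$ is the base change, in $\MS$, of the smash product $H\Z\wedge H\Z$ formed in $\SH(\Z)$.
\end{corollary}

\begin{proof}
The first assertion follows from Theorem~\ref{thm:main} and (S4). Tensoring with a dualizable object preserves $\A^1$-invariance, so $H\Z_\Z\otimes H\Z_\Z$ is already $\A^1$-invariant. Now apply Theorem~\ref{thm:bc}.
\end{proof}

\subsection{Slices of algebraic cobordism}
Call an object of $\MS(S)$ \emph{$n$-effective} if it lies in the localizing subcategory generated by the objects $T^n\otimes X_+$, $X\in\Sm_S$. These subcategories define slice functors $s_n$ as in $\SH(S)$.

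\begin{corollary}
For every $n$, $s_n\MGL\simeq T^n\otimes H\Z\otimes L_n$ in $\MS(S)$.
\end{corollary}

\begin{proof}
We adapt Spitzweck's argument \cite{Sp1}. Filter the $\MGL$-module $\MGL$ by the powers of $a_j$, placing $T^{jm}\otimes\MGL$ in filtration $jm$. Form the tensor product over $\MGL$ of these filtered modules for all $j$. The result is a filtration $F^*$ with $F^0=\MGL$, in which $F^n$ is $n$-effective by (S4). The quotient $F^n/F^{n+1}$ is a sum of copies of $T^n\otimes E$, indexed by the monomials of degree $n$ in the $a_j$.

By Theorem~\ref{thm:main}, this quotient is $T^n\otimes H\Z\otimes L_n$. By (M1), it receives no nonzero maps from $(n+1)$-effective objects. Hence $F^*$ is the slice filtration.
\end{proof}

\end{document}
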